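\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tF}{\tilde{F}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Soliton resolution for the energy-critical INLS]
{Soliton resolution without symmetry for the energy-critical inhomogeneous
nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical equation
$i\partial_tu+\Delta u+|x|^{-\alpha}|u|^{\beta}u=0$ in dimensions three and four,
for $\alpha$ close to $2$. We prove that a solution bounded in $\dot H^1$ splits
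asymptotically into a free wave and finitely many rescaled ground states, provided
that its scale-invariant amplitude eventually stays below $2^{1/\beta}$ times that
of the ground state. For global solutions this condition is also necessary. No
symmetry is assumed, the energy may be arbitrarily large, and the convergence holds
in $\dot H^1$ along all times.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the asymptotic behavior of large solutions to the
focusing inhomogeneous nonlinear Schr\"odinger equation (INLS)
\begin{equation}\label{INLS}
\left\{
\begin{aligned}
&i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|x|^{-\alpha}|u|^\beta u,\\
&u(0)=u_0\in\dot H^1(\R^n),
\end{aligned}
\right.
\end{equation}
where $n\ge3$, $0<\alpha<2$ and $\beta=(4-2\alpha)/(n-2)$. With $\nu=(n-2)/2$, the
scaling $u\mapsto\lambda^{-\nu}u(t/\lambda^2,x/\lambda)$ preserves both the equation
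and the $\dot H^1$ norm, so the problem is energy-critical. By a solution we mean a
function $u\in C([0,T);\dot H^1)$, $0<T\le\infty$, which satisfies \eqref{INLS} in
$\dot H^{-1}$. The ground states are the stationary solutions $e^{i\theta}W_\lambda$,
where
$$
W(x)=\frac{((n-\alpha)(n-2))^{1/\beta}}{(1+|x|^{2-\alpha})^{2/\beta}},\qquad
W_\lambda(x)=\lambda^{-\nu}W(x/\lambda).
$$
The \textit{soliton resolution conjecture} predicts that a solution bounded in
$\dot H^1$ is asymptotically the sum of a free wave and of decoupled stationary
solutions.

We begin with what is known for \eqref{INLS}. Lee and Seo \cite{LS} established local
well-posedness and small data scattering in $H^1$ for $\alpha<\min\{2,n/2\}$. See
\cite{YZL} for the homogeneous space and for large data in the defocusing case, and
\cite{L} for $n=3$, $\alpha<11/6$. In the focusing case, scattering below the ground
state was obtained, in various ranges of $n$ and $\alpha$, by Cho, Hong and Lee
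\cite{CHL,CL} for radial data and by Guzm\'an, Murphy and Xu \cite{GM,GX} for general
data. These works follow the method of Kenig and Merle \cite{KM}. Solutions at the
energy of $W$ were studied in \cite{LYZ}. None of these results describes solutions
far above that energy.

For the energy-critical wave equation the conjecture is known in the radial case
\cite{DKM,JL}, and along a sequence of times without symmetry \cite{DJKM}. A virial
identity which controls $\int\|\partial_tu\|_{L^2}^2dt$ is at the basis of
\cite{JL,DJKM}. The usual virial identity for Schr\"odinger equations gives no such
control, and for $\alpha=0$ the conjecture is described as completely open in
\cite{JLX}. Tao \cite{T} obtained a decomposition into radiation and a compact part
for intercritical equations in high dimensions, but the compact part is not
identified. Resolution into solitons has been proved for models with a self-dual
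structure \cite{KKO,KK}.

Here we prove the conjecture for \eqref{INLS} in a range of large data with no
symmetry. We measure the amplitude of a function by the scale-invariant norm
$$
\|f\|_X=\sup_{\rho>0}\frac1\rho\,\|f\|_{L^2(|x|<\rho)}.
$$
Hardy's inequality gives $\|f\|_X\le\nu^{-1}\|\nabla f\|_{L^2}$, but this norm is much
weaker than the energy norm. In particular $\|e^{it\Delta}\phi\|_X\to0$ as
$t\to\infty$ for every $\phi\in\dot H^1$. Our main result is the following.

\begin{thm}\label{thm1}
Let $n\in\{3,4\}$ and $0<K<n^2/4-1$. There is $\alpha_0=\alpha_0(n,K)<2$ with the
following property. Let $\alpha_0<\alpha<2$, and let $u$ be a solution of
\eqref{INLS} on $[0,T)$ such that
\begin{equation}\label{hyp}
\sup_{t<T}\|\nabla u(t)\|_{L^2}<\infty\quad\text{and}\quad
\limsup_{t\to T}\|u(t)\|_X<K^{1/\beta}.
\end{equation}
Then there exist $\phi\in\dot H^1$, an integer $J\ge0$, phases $\theta_j(t)$ and
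scales $\lambda_j(t)$ such that
\begin{equation}\label{res}
\lim_{t\to T}\bigg\|u(t)-e^{it\Delta}\phi
-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}\bigg\|_{\dot H^1}=0,\qquad
\lim_{t\to T}\frac{\lambda_{j+1}(t)}{\lambda_j(t)}=0.
\end{equation}
Moreover $\lambda_1(t)=o(\sqrt t)$ if $T=\infty$, and $\lambda_1(t)=o(\sqrt{T-t})$ if
$T<\infty$. If $n=3$, then $J\le1$.
\end{thm}

The bound $K^{1/\beta}$ can be taken exponentially larger than the amplitude of $W$,
and it imposes no restriction on the radiation of a global solution. This is made
precise in the next theorem.

\begin{thm}\label{thm2}
Let $n\in\{3,4\}$ and let $\alpha<2$ be sufficiently close to $2$.

\textup{(a)} The conclusion of Theorem \ref{thm1} holds for every solution with
$$\limsup_{t\to T}\|\nabla u(t)\|_{L^2}\le2^{1/\beta}\|\nabla W\|_{L^2}.$$

\textup{(b)} A global solution which is bounded in $\dot H^1$ satisfies \eqref{res} if
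and only if
$$\limsup_{t\to\infty}\|u(t)\|_X\le2^{1/\beta}\|W\|_X.$$
In that case $\|u(t)\|_X$ converges either to $0$ or to $\|W\|_X$.
\end{thm}

To our knowledge this is the first large data soliton resolution theorem for a
non-integrable Schr\"odinger equation without symmetry. It is not the full
conjecture. We need $\alpha$ close to $2$ and $n\le4$, and we say nothing about
solutions violating \eqref{hyp}. Some bound on the amplitude is needed if only ground
states are to appear, since there are stationary solutions which are odd in $x_1$
(reflect those of \cite{E}). No existence theory is used in the proofs. For $n=3$ our
range of $\alpha$ is not covered by \cite{L}, so in the Appendix we check that local
solutions exist for a dense set of data.

The proof rests on a global space-time bound for $\partial_tu$ in the region
$|x|^2|\omega|\lesssim1$, where $\omega$ is the frequency in time (Proposition
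\ref{main}). It replaces the wave equation estimate mentioned above. We obtain it from
the multiplier $i(x\cdot\nabla+\nu)\partial_tu$, a scaling analogue of the multiplier
$i\partial_x\partial_tu$ which yields a higher conservation law of the
one-dimensional cubic equation. The resulting identity has one error term, which
involves the radial current. We show that this current is controlled by
$\Delta u+F(u)$ at each fixed time (Proposition \ref{static}), and the error is then
absorbed because it carries a factor $\beta$. The region $|x|^2|\omega|\gg1$ is handled
by a Morawetz estimate. Measuring regularity in time, which avoids differentiating
the singular weight, is an idea of Kato \cite{K} and Pecher \cite{P}. The cylindrical
variables are classical (see \cite{CW}), and the last step is the compactness argument
of Struwe \cite{S}.

Section \ref{sec2} collects the weighted estimates, Section \ref{sec3} contains the
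space-time bound, and the theorems are proved in Section \ref{sec4}.

In what follows $n\in\{3,4\}$, $0<K<n^2/4-1$ and $\beta$ is small. The constants
implicit in $\lesssim$ and $\sim$ depend only on $n$ and $K$, except in Section
\ref{sec4} and the Appendix, where they may also depend on $\beta$ and $u$. An
unlabelled norm $\|\cdot\|$ is the $L^2$ norm in all the variables present. We write
$2^*=2n/(n-2)$ and $\Omega_\rho=\{\rho\le|x|\le2\rho\}$.

\section{Weighted estimates}\label{sec2}

\subsection{Smoothing estimates}
We shall use the Kato--Yajima estimates \cite{KY}
\begin{equation}\label{ky}
\big\||x|^{\gamma-1}|\nabla|^\gamma e^{it\Delta}\phi\big\|_{L^2_{t,x}}
\lesssim\|\phi\|_{L^2}
\end{equation}
with $\gamma=0$ and $\gamma=1/4$, and the following consequences of Plancherel's
theorem:
\begin{equation}\label{pl}
\int_0^\infty\|(e^{ih\Delta}-1)\phi\|_{L^2}^2\frac{dh}{h^2}
\sim\int_0^\infty\|(e^{ih\Delta}-1)\phi\|_{\dot H^{1/2}}^2\frac{dh}{h^{3/2}}
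\sim\|\nabla\phi\|^2.
\end{equation}
For a function $z$ on $\R\times\R^n$ put $D_hz(t,x)=z(t+h,x)-z(t,x)$ and
$$
\|z\|_\tau^2=\frac1\tau\int_0^\tau\iint
\big|z(t+\tau'|x|^2,x)-z(t,x)\big|^2\,dx\,dt\,d\tau',\qquad\tau>0.
$$
Let $\hat z(\omega,x)=\int e^{i\omega t}z(t,x)dt$ and $Y=|x|^2|\omega|$. If
$z(\cdot,x)\in L^2(\R)$ for almost every $x$, then
\begin{equation}\label{four}
\|z\|_\tau^2\sim\iint\min\{1,\tau Y\}^2|\hat z|^2\,dx\,d\omega,
\end{equation}
and hence $\|z\|_\tau\lesssim\|z\|_{\tau'}\lesssim(\tau'/\tau)\|z\|_\tau$ for
$\tau\le\tau'$.

\begin{lem}\label{half}
Let $z=\mathbf 1_{\{\pm t>0\}}e^{it\Delta}\phi$ and $0<\tau\le4$. Then
$$
\big\||x|^{-2}z\big\|_\tau\lesssim\tau^{1/2}\|\nabla\phi\|\quad\text{and}\quad
\big\||x|^{-1}\nabla z\big\|_\tau\lesssim\|\nabla\phi\|.
$$
\end{lem}

\begin{proof}
The second bound follows from \eqref{ky}. For the first we treat the sign $+$, the
other being similar. We have
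$|D_hz|\le|e^{it\Delta}(e^{ih\Delta}-1)\phi|
+\mathbf 1_{\{-h<t<0\}}|e^{i(t+h)\Delta}\phi|$.
Change variables to $h=\tau'|x|^2$, and note that
$\tau^{-1}|x|^{-6}\le\tau h^{-2}|x|^{-2}$ when $h\le\tau|x|^2$. By \eqref{ky} and
\eqref{pl} the first term contributes $O(\tau\|\nabla\phi\|^2)$ to
$\||x|^{-2}z\|_\tau^2$. The second contributes at most
$$
\int|x|^{-4}\int_0^{\tau|x|^2}|e^{it\Delta}\phi|^2dt\,dx
\le2\tau\big\||x|^{-1}\phi\big\|^2
+2\tau^2\int_0^\infty\|(e^{it\Delta}-1)\phi\|^2\frac{dt}{t^2},
$$
and we conclude by Hardy's inequality and \eqref{pl}.
\end{proof}

\subsection{Estimates for the nonlinear term}
The next lemma is always used together with the inequality
$|F(u)-F(u')|\lesssim|x|^{-\alpha}(|u|^\beta+|u'|^\beta)|u-u'|$.

\begin{lem}\label{nl}
If $\beta\le1/(4n)$ and $\|u\|_X^\beta\le3$, then for all $\rho>0$
$$
\big\||x|^{-\alpha}|u|^\beta z\big\|_{L^2(\Omega_\rho)}\lesssim
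\big\||x|^{-2}z\big\|_{L^2(\Omega_\rho)}^{7/8}
\big\||x|^{-2}|z|+|x|^{-1}|\nabla z|\big\|_{L^2(\Omega_\rho)}^{1/8}.
$$
\end{lem}

\begin{proof}
By scaling we may take $\rho=1$. Since $8n\beta\le2$, the function $|u|^\beta$ is
bounded in $L^{8n}(\Omega_1)$. It remains to apply H\"older's inequality and the
Gagliardo--Nirenberg inequality $\|z\|_{L^r}\lesssim\|z\|_{L^2}^{7/8}\|z\|_{H^1}^{1/8}$
on $\Omega_1$, where $1/r=1/2-1/(8n)$.
\end{proof}

\subsection{An estimate for the radial current}
Write $x=e^s\sigma$ with $(s,\sigma)\in\Cy=\R\times S^{n-1}$. We call $v=e^{\nu s}u$
the \textit{cylindrical form} of $u$. The map $u\mapsto v$ is an isomorphism from
$\dot H^1(\R^n)$ onto $H^1(\Cy)$, and it turns scaling into translation in $s$. We
have $\Delta u+F(u)=-e^{-(\nu+2)s}\E(v)$, where
$$
\E(v)=-v_{ss}-\Delta_\sigma v+\nu^2v-N(v),\qquad N(v)=|v|^\beta v.
$$
In particular $\|\Delta u+F(u)\|=\|e^{-s}\E(v)\|$. The cylindrical form of $W$ is
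\begin{equation}\label{sech}
\big(\nu^2(\beta+2)/2\big)^{1/\beta}\operatorname{sech}^{2/\beta}(\beta\nu s/2).
\end{equation}

\begin{prop}\label{static}
There are $\beta_0,C_*>0$, depending only on $n$ and $K$, such that the following
holds for $\beta<\beta_0$. Let $u\in\dot H^1$ satisfy $\|u\|_X^\beta\le K$, and
suppose that $g=e^{-s}\E(v)\in L^2(\Cy)$. Then
\begin{equation}\label{cur}
\big\|e^{-s}|v|^{\beta-1}\im(\bar vv_s)\big\|\le C_*\|g\|.
\end{equation}
If $g=0$, then $u$ is zero or a ground state.
\end{prop}

\begin{proof}
Write $v=v_0(s)+v_1(s,\sigma)$, where $v_0$ is the mean of $v$ over the sphere, and
set $v_*=\max\{|v|,|v_0|\}$. On each slab $\Cy_j=[j,j+1]\times S^{n-1}$ we have
$\|v_*\|_{L^2(\Cy_j)}\lesssim K^{1/\beta}$. Fix $K<K'<n^2/4-1$ and let
$\lambda=(K'/(1+\beta))^{1/\beta}$. For $\beta\le1/2$,
\begin{equation}\label{mu}
(1+\beta)v_*^\beta\le K'+\mu',\qquad\text{where }\mu'=K'(v_*/\lambda)^{1/2}.
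\end{equation}
Now $\|\mu'\|_{L^4(\Cy_j)}\lesssim(K^{1/\beta}/\lambda)^{1/2}$, which tends to zero with
$\beta$. As $H^1(\Cy_j)\subset L^4(\Cy_j)$, we get
\begin{equation}\label{mu2}
\|\mu'z\|\le o(1)\|z\|_{H^1(\Cy)}\quad\text{as }\beta\to0.
\end{equation}
We also note that $|N(v)-N(v_0)|\le(K'+\mu')|v_1|$.

\subsubsection*{The non-radial part}
Let $\psi=\min\{e^{-s},k\}$ with $k>0$, so that $|\psi'|\le\psi$, and put $z=\psi v_1$.
Test the equation $\E(v)=e^sg$ with $\psi^2v_1$. Since $N(v_0)$ is orthogonal to $v_1$
on each sphere, we obtain
$$
\|\nabla z\|^2+(\nu^2-1-K')\|z\|^2\le\|g\|\|z\|+\|\mu'z\|\|z\|.
$$
Here $\|\nabla z\|^2\ge(n-1)\|z\|^2$ because $z$ has mean zero on spheres, and
$n-1+\nu^2=n^2/4>1+K'$. By \eqref{mu2} we get $\|z\|_{H^1}\lesssim\|g\|$ for small
$\beta$. Let $k\to\infty$. Then $\|e^{-s}(N(v)-N(v_0))\|\lesssim\|g\|$, and elliptic
regularity gives
\begin{equation}\label{nr}
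\|e^{-s}v_1\|_{H^2(\Cy)}\lesssim\|g\|.
\end{equation}
Averaging the equation over the sphere, we also find
\begin{equation}\label{ode}
-v_0''+\nu^2v_0-N(v_0)=e^sg_0,\qquad\|g_0\|_{L^2(\R)}\lesssim\|g\|.
\end{equation}

\subsubsection*{The radial part}
Both $v_0$ and $v_0'$ vanish at $-\infty$. Set
$$
Q(s)=\int_{-\infty}^se^{s'}|g_0|\,(|v_0|+2|v_0'|)\,ds',\qquad R=(|v_0|^2+Q)^{1/2}.
$$
Multiplying \eqref{ode} by $\bar v_0$ and by $\bar v_0'$ and integrating, we get
\begin{equation}\label{poh}
|\im(\bar v_0v_0')|\le Q,\qquad
\Big||v_0'|^2-\nu^2|v_0|^2+\frac2{\beta+2}|v_0|^{\beta+2}\Big|\le Q.
\end{equation}
Since $\nu\le1$, it follows that $|v_0'|\le R$ and $Q'\le3e^s|g_0|R$. Let
$$\kappa=\min\{R^\beta,1\},\qquad\eta=e^{-s}Q/R,$$
with $\eta=0$ where $Q=0$. By \eqref{poh},
$$
RR'\ge-\frac12(|v_0|^2+|v_0'|^2)\ge-R^2+\frac{|v_0|^{\beta+2}}{\beta+2}+\frac Q2
\ge-\Big(1-\frac\kappa9\Big)R^2,
$$
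where the last step follows by considering the cases $Q\ge R^2/2$ and
$|v_0|^2\ge R^2/2$. At almost every point where $Q>0$ we have
$\kappa'=\beta'\kappa R'/R$ with $\beta'\in\{0,\beta\}$, and
$\eta'=e^{-s}Q'/R-\eta(1+R'/R)$. Therefore
\begin{align}
(\kappa\eta^2)'&\le6\kappa\eta|g_0|-\kappa\eta^2\big(2+(2-\beta')R'/R\big)
\le6\kappa\eta|g_0|-\tfrac19(\kappa\eta)^2,\label{d1}\\
(\kappa^2\eta^2)'&\le6\kappa^2\eta|g_0|-\kappa^2\eta^2\big(2+(2-2\beta')R'/R\big)
\le6\kappa\eta|g_0|.\label{d2}
\end{align}
The function $\eta\le e^{-s}Q^{1/2}$ is continuous, and $\eta(s_k)\to0$ along some
sequence $s_k\to-\infty$. Indeed, if $s_k$ is a point where $R$ attains its maximum on
$(-\infty,-k]$, then $Q(s_k)\le3R(s_k)e^{s_k}\|g_0\|_{L^2(-\infty,s_k)}$. Integrating
\eqref{d1} from $s_k$ gives $\|\kappa\eta\|\le54\|g_0\|$. Integrating \eqref{d2} from
an arbitrary point of $[j-1,j]$, averaging over that point and summing in $j$, we then
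obtain
\begin{equation}\label{rad}
\sum_{j\in\mathbb Z}\sup_{[j,j+1]}(\kappa\eta)^2\lesssim\|g_0\|^2.
\end{equation}

\subsubsection*{Proof of \eqref{cur}}
Let $y=|\im(\bar vv_s)|/|v|$. We claim that
\begin{equation}\label{y}
y\le4|v_1|+|\partial_sv_1|+4(Q/R)\mathbf 1_{\{|v_1|<R/4\}}.
\end{equation}
We always have $y\le R+|\partial_sv_1|$. This proves \eqref{y} when $|v_1|\ge R/4$, and
also when $|v_1|<R/4$ and $|v_0|\le R/2$, for then $Q\ge3R^2/4$. In the remaining case
$|v|\ge R/4$, and \eqref{y} follows from
$|\im(\bar vv_s)|\le Q+|v_1|R+|v||\partial_sv_1|$.

Multiply \eqref{y} by $e^{-s}|v|^\beta$. The first two terms are $O(\|g\|)$ in $L^2$ by
\eqref{mu}, \eqref{mu2} and \eqref{nr}. Where $|v_1|<R/4$ we have $|v|\le2R$, and hence
$|v|^\beta\le(2+|v|^\beta)\kappa$. Since $|v|^\beta$ is bounded in $L^2(\Cy_j)$
uniformly in $j$, the third term is $O(\|g\|)$ by \eqref{rad}. This proves
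\eqref{cur}.

Finally, let $g=0$. Then $v_1=0$ and $Q=0$. By \eqref{poh} and uniqueness for
\eqref{ode}, $v_0$ is a unimodular constant times a real solution of zero energy. Such
a solution is zero or, up to sign, a translate of \eqref{sech}.
\end{proof}

\section{The space-time estimate}\label{sec3}

In this section $u$ is a solution on $[0,T)$ with
\begin{equation}\label{stand}
M=\sup_{t<T}\|\nabla u(t)\|_{L^2}<\infty,\qquad\sup_{t<T}\|u(t)\|_X^\beta\le K.
\end{equation}
For $0<t_1<t_2<T$ we set $\tu=\mathbf 1_{[t_1,t_2]}u$ and $\tF=F(\tu)$. Then
\begin{equation}\label{jump}
i\partial_t\tu+\Delta\tu+\tF=d:=i\delta_{t_1}u(t_1)-i\delta_{t_2}u(t_2)
\end{equation}
on all of $\R\times\R^n$. The quantities to be estimated are
$$
a_\tau=\big\||x|^{-2}\tu\big\|_\tau,\qquad
b_\tau=\big\||x|^{-1}\nabla\tu\big\|_\tau,\qquad c_\tau=\|\tF\|_\tau.
$$
We first need to know that $a_\tau$ and $c_\tau$ are finite. The following qualitative
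lemma is proved in the Appendix.

\begin{lem}\label{qual}
Let $\zeta=(\tilde v,N(\tilde v))$, where $\tilde v$ is the cylindrical form of $\tu$.
If $t_1$ and $t_2$ lie outside a certain null set, then
$$
|\hat\zeta(\omega,s,\sigma)|\le k(\omega,s,\sigma)+(1+|\omega|)^{-1}k_0(s,\sigma)
$$
with $|\omega|^{1/2}k\in L^2(\R\times\Cy)$ and $k_0\in L^2(\Cy)$.
\end{lem}

We call such times \textit{admissible}. With $\ell(y)=\min\{y,1/y\}$, \eqref{four} and
the lemma give
\begin{equation}\label{fin}
a_\tau^2+c_\tau^2\sim\tau\iint|\omega|\,\ell(\tau Y)|\hat\zeta|^2\le C(u,t_1,t_2)\,\tau.
\end{equation}
Our aim is a bound which does not depend on the interval.

\begin{prop}\label{main}
Let $\beta$ be sufficiently small in terms of $n$ and $K$. For all admissible
$t_1<t_2$ and $0<\tau\le1$,
$$
a_\tau\lesssim\tau^{1/2}M,\qquad b_\tau\lesssim M,\qquad c_\tau\lesssim\tau^{7/16}M.
$$
\end{prop}

Let $L\ge1$ be a large constant to be chosen. Until then the implicit constants are
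independent of $L$. Put
$$
A=\sup_{0<\tau\le1/L}(L\tau)^{-1/2}a_\tau,\qquad B=b_{1/L}.
$$
By \eqref{fin}, $A$ is finite. Applying Lemma \ref{nl} to $z=D_h\tu$, and then
H\"older's inequality in $t$, $h$ and the dyadic radius $\rho$, we get
\begin{equation}\label{c}
c_\tau\lesssim a_\tau^{7/8}(a_\tau+b_\tau)^{1/8}
\lesssim(L\tau)^{7/16}A^{7/8}(A+B)^{1/8},\qquad0<\tau\le4/L.
\end{equation}

\subsection{High frequencies}
Far from the origin, oscillations in time propagate, and they are controlled by the
energy at the two endpoints.

\begin{lem}\label{hi}
We have $B\lesssim A+M$.
\end{lem}

\begin{proof}
Let $w$ be equal to $u$ on $[t_1,t_2]$ and continued by the free flow on both sides.
By Lemma \ref{half},
\begin{equation}\label{w}
\big\||x|^{-2}w\big\|_\tau\lesssim a_\tau+\tau^{1/2}M,\qquad
B\lesssim\big\||x|^{-1}\nabla w\big\|_{1/L}+M.
\end{equation}
Fix $h>0$. Since $w_t$ is bounded in $\dot H^{-1}$, the function $z=D_hw$ belongs to
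$C(\R;H^1)$. It solves $iz_t+\Delta z=-D_h\tF$, and for large $|t|$ it is a free wave
with data $(e^{ih\Delta}-1)u(t_1)$ or $(e^{ih\Delta}-1)u(t_2)$.

Let $\varphi(r)=\exp(-(r-1)^{-1/2})$ for $r>1$ and $\varphi(r)=0$ for $r\le1$. Then
$\varphi^2\le2r^{3/2}\varphi'$ and $|\varphi^{(j)}|\lesssim r^{-j}$ for $j\le3$, while
$\min\{\varphi',\varphi/r\}\gtrsim r^{-3/2}$ for $r\ge2$. For the vector field
$Z=\varphi(|x|/\rho)x/|x|$, the Morawetz identity reads
\begin{align*}
\frac d{dt}\im\int\bar z\,Z\cdot\nabla z
&=\int\frac2\rho\varphi'|\partial_rz|^2
+\frac{2\varphi}{|x|}\big(|\nabla z|^2-|\partial_rz|^2\big)
-\frac12(\Delta\dv Z)|z|^2\\
&\quad-\re\int\overline{D_h\tF}\,(2Z\cdot\nabla z+z\dv Z).
\end{align*}
It is justified by regularization, as $D_h\tF\in L^\infty_tL^2_x$ on the support of
$Z$. Multiplication by $Z$ is bounded on $L^2$ and on $\dot H^1$, hence on
$\dot H^{1/2}$, so the integral on the left is $O(\|z\|_{\dot H^{1/2}}^2)$. Also
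$$
2\varphi|\partial_rz||D_h\tF|\le\rho^{-1}\varphi'|\partial_rz|^2
+2\rho^{-1/2}|x|^{3/2}|D_h\tF|^2.
$$
Integrating over all times, we obtain
$$
\iint_{|x|\ge2\rho}\frac{\rho^{1/2}}{|x|^{3/2}}|\nabla z|^2
\lesssim\sum_{j=1,2}\|(e^{ih\Delta}-1)u(t_j)\|_{\dot H^{1/2}}^2
+\iint_{|x|\ge\rho}\frac{|z|^2}{|x|^3}+\frac{|x|^{3/2}}{\rho^{1/2}}|D_h\tF|^2.
$$
Now take $\rho=\sqrt{Lh}/2$, integrate against $dh/(\rho h)$, and substitute
$h=\tau|x|^2$ for each $x$. Using \eqref{pl}, we find
$$
\big\||x|^{-1}\nabla w\big\|_{1/L}^2\lesssim M^2
+\sum_\tau\Big((L\tau)^{-1/2}\big\||x|^{-2}w\big\|_\tau^2+(L\tau)^{-3/4}c_\tau^2\Big),
$$
where $\tau$ runs over the values $2^{2-j}/L$, $j\ge0$. By \eqref{fin} and \eqref{w}
the right-hand side is finite, so $B<\infty$. Then \eqref{c} and \eqref{w} give
$B^2\lesssim M^2+A^{7/4}(A+B)^{1/4}$, and the lemma follows.
\end{proof}

\subsection{Low frequencies}
Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. We average in time on the local
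parabolic scale:
$$
\Pi z(t,x)=\int_0^1z(t-\tau|x|^2/L,x)\chi(\tau)\,d\tau,\qquad U=\Pi\tu.
$$
Thus $\hat U=m\hat\tu$ with $m=\hat\chi(\omega|x|^2/L)$, and $|m|\ge1/2$ for $Y\le L/2$.
By Minkowski's inequality $\|U(t)\|_X\lesssim K^{1/\beta}$. Increasing $K$ slightly
and taking $\beta$ small, we may therefore assume that $\|U(t)\|_X^\beta\le K$ for all
$t$. We also have $U\in L^2_t\dot H^1$.

By \eqref{jump}, $U$ solves
\begin{equation}\label{U}
iU_t+\Delta U+F(U)=f:=[\Delta,\Pi]\tu+\big(F(U)-\tF\big)+(1-\Pi)\tF+\Pi d.
\end{equation}
With $y=Y/L$, we have $|1-m|\lesssim\min\{1,y\}$ and
\begin{equation}\label{sym}
y|m|+(1+y)|x||\nabla m|+|x|^2|\Delta m|\lesssim\min\{y,y^{-2}\}.
\end{equation}
By \eqref{four} it follows that
\begin{equation}\label{Ut}
\|U_t\|+\big\||x|\nabla U_t\big\|\lesssim L(A+B),
\end{equation}
and that $[\Delta,\Pi]\tu$, $|x|^{-2}(U-\tu)$ and $|x|^{-1}\nabla(U-\tu)$ are $O(A+B)$
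in $L^2_{t,x}$. The same bound then holds for $F(U)-\tF$ by Lemma \ref{nl}, and for
$(1-\Pi)\tF$ by \eqref{c}. Finally, $\int|m|^2d\omega\sim L|x|^{-2}$, so Hardy's
inequality gives $\|\Pi d\|\lesssim L^{1/2}M$. Hence
\begin{equation}\label{f}
\|f\|\lesssim A+B+L^{1/2}M.
\end{equation}

\begin{lem}\label{ell}
We have $A^2\lesssim L^{-2}\|U_t\|^2+L^{-1}(A+B+M)^2$.
\end{lem}

\begin{proof}
Let $\tau\le1/L$. In the integral \eqref{four} for $a_\tau^2/(L\tau)$, the region
$Y\le L/2$ contributes
$$
\frac\tau L\iint_{Y\le L/2}\omega^2|\hat\tu|^2\lesssim L^{-2}\|U_t\|^2.
$$
In the remaining region the integrand is
$L^{-1}|x|^{-2}\ell(\tau Y)|\omega||\hat\tu|^2$. The Fourier transform of \eqref{jump}
is $(\omega+\Delta)\hat\tu=\hat d-\hat\tF$. Test it with $\psi^2\hat\tu$, where $\psi$ is
a cutoff equal to $1$ on $\Omega_\rho$ and supported in
$\Omega_\rho^*=\{\rho/2\le|x|\le4\rho\}$. This gives
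$$
|\omega|\int_{\Omega_\rho}|\hat\tu|^2\lesssim\int_{\Omega_\rho^*}
|\nabla\hat\tu|^2+\rho^{-2}|\hat\tu|^2+|\omega|^{-1}|\hat\tF|^2+|\omega|^{-1}|\hat d|^2.
$$
Multiply by $L^{-1}\rho^{-2}\ell(\tau\rho^2|\omega|)$, integrate over
$\rho^2|\omega|\ge L/8$, and sum over dyadic $\rho$. Since $\ell\le1$, the first three
terms contribute $O(L^{-1}(B^2+a_{1/L}^2+c_{1/L}^2))$, which is $O(L^{-1}(A+B)^2)$ by
\eqref{c}. The last one contributes $O(L^{-1}M^2)$, because
$|\hat d|\le|u(t_1)|+|u(t_2)|$ and $\int_0^\infty\ell(y)\,dy/y=2$.
\end{proof}

The next lemma is the virial estimate described in the introduction.

\begin{lem}\label{vir}
If $\beta$ is sufficiently small, then
$\|U_t\|^2\lesssim\|f\|\big(\|U_t\|+\||x|\nabla U_t\|\big)$.
\end{lem}

\begin{proof}
Let $V$ be the cylindrical form of $U$, and put $\mu=|V|^\beta$ and
$f_*=e^{(\nu+2)s}f$. Then \eqref{U} becomes
\begin{equation}\label{V}
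ie^{2s}V_t+V_{ss}+\Delta_\sigma V-\nu^2V+\mu V=f_*,
\end{equation}
and $\|e^sV_t\|=\|U_t\|$, $\|e^{-s}f_*\|=\|f\|$. On each bounded range of $s$, $V$ is
smooth and compactly supported in $t$ with values in $H^2$. This follows from
$\Delta U=-iU_t+\Pi(d-\tF)+[\Delta,\Pi]\tu$.

Let $\psi(s)$ be a cutoff equal to $1$ for $|s|\le S$, supported in $|s|\le2S$, with
$|\psi'|\lesssim1/S$. Multiply \eqref{V} by $-i\psi\bar V_{st}$, take the real part and
integrate over $\R\times\Cy$. The first term gives
$-\int(\psi+\psi'/2)e^{2s}|V_t|^2$. The next three give
$$
-\frac12\im\int\psi'\big(V_s\bar V_{st}-\nabla_\sigma V\cdot\nabla_\sigma\bar V_t
-\nu^2V\bar V_t\big).
$$
The nonlinear term gives $-I$, where $I=\int\psi\mu\im(\bar VV_{st})$. Let
$\Theta=\im(\bar V_tV_s)$. Integrating by parts in $t$ and in $s$ respectively,
\begin{align*}
-I&=\int\psi\big(\mu_t\im(\bar VV_s)+\mu\Theta\big),\\
-I&=\int\psi\big(\mu_s\im(\bar VV_t)-\mu\Theta\big)+\int\psi'\mu\im(\bar VV_t).
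\end{align*}
This is legitimate because $N$ is $C^1$; the terms containing $\mu_t$ or $\mu_s$ are
taken to be zero where $V=0$. In polar coordinates for $V$ one checks that
$$\mu_t\im(\bar VV_s)-\mu_s\im(\bar VV_t)=\beta\mu\Theta.$$
Subtracting the two formulas for $I$ therefore yields
$(\beta+2)\int\psi\mu\Theta=\int\psi'\mu\im(\bar VV_t)$. Altogether,
\begin{equation}\label{id}
\int\Big(\psi+\frac{\psi'}2\Big)e^{2s}|V_t|^2
=\int\psi\,\mu_t\im(\bar VV_s)-\im\int\psi f_*\bar V_{st}+\mathcal R_S,
\end{equation}
where, by Plancherel's theorem,
$$
|\mathcal R_S|\lesssim\frac1S\int_{S\le|s|\le2S}|\omega|
\Big(|\nabla\hat V|^2+|\hat V|^2+|\widehat{N(V)}||\hat V|\Big).
$$

We claim that $\mathcal R_S\to0$ as $S\to\infty$. In this step constants may depend on
$L$, $u$, $t_1$ and $t_2$. Write $\zeta=(\zeta_1,\zeta_2)$ as in Lemma \ref{qual}. By
the bounds leading to \eqref{Ut} and \eqref{f}, there are $g_1,g_2\in L^2(\R\times\Cy)$
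with
$$
\hat V=m\hat\zeta_1,\qquad\widehat{N(V)}=m\hat\zeta_2+e^sg_1,\qquad
(-\partial_s^2-\Delta_\sigma+\nu^2)\hat V=m\hat\zeta_2+e^sg_2.
$$
We estimate $\nabla\hat V$ by testing the last equation with a cutoff times $\hat V$.
Since $\int|\omega|e^s|g_j||\hat V|\lesssim\|g_j\|\|U_t\|<\infty$, this gives
$$
|\mathcal R_S|\le\frac CS+\frac CS\int_{S/2\le|s|\le3S}|\omega||m|^2|\hat\zeta|^2.
$$
Now $\int|\omega|(1+|\omega|)^{-2}|m|^2d\omega\le C(1+|s|)$. By Lemma \ref{qual} the
right-hand side is thus at most $C/S+C\int_{|s|\ge S/2}k_0^2$, which proves the claim.

Next, $|\mu_t\im(\bar VV_s)|\le\beta|V_t||V|^{\beta-1}|\im(\bar VV_s)|$. Proposition
\ref{static} applies to $U(t)$ for almost every $t$, and
$\|\Delta U+F(U)\|\le\|U_t\|+\|f\|$. Letting $S\to\infty$ in \eqref{id}, we obtain
$$
\|U_t\|^2\le C_*\beta\|U_t\|\big(\|U_t\|+\|f\|\big)+\|f\|\|e^sV_{st}\|.
$$
As $\|e^sV_{st}\|\lesssim\|U_t\|+\||x|\nabla U_t\|$, the lemma holds when
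$C_*\beta\le1/2$.
\end{proof}

\subsubsection*{Proof of Proposition \ref{main}}
By Lemma \ref{vir}, \eqref{Ut} and \eqref{f},
$$\|U_t\|^2\lesssim L(A+B)(A+B+L^{1/2}M).$$
Inserting this into Lemma \ref{ell} and using Lemma \ref{hi}, we get
$$
A^2\lesssim L^{-1}(A+B)^2+M^2\lesssim L^{-1}A^2+M^2.
$$
Since $A<\infty$, we may fix $L=L(n,K)$ so large that $A\lesssim M$. Then
$B\lesssim M$ as well. The proposition follows from \eqref{c} and from
$\|z\|_\tau\lesssim L\|z\|_{\tau/L}$. \qed

\section{The soliton resolution in $\dot H^1$}\label{sec4}

We now prove Theorems \ref{thm1} and \ref{thm2}. Discarding an initial time interval,
we may assume \eqref{stand}. Fix an admissible $t_1$ and translate time so that
$t_1=0$ and $u(t_1)=u_0$. The value of $\Pi z$ at time $t$ depends only on earlier
values of $z$. Hence $U(t)$ is independent of $t_2>t$, and we obtain a function $U$ on
$(-\infty,T)$ which vanishes for $t\le0$. The same applies to
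$$
H=\tu-U,\qquad E=\Delta U+F(U),\qquad
G=-(1-\Pi)\tF-[\Delta,\Pi]\tu-i\Pi(\delta_0u_0).
$$
Any bound which is uniform in $t_2$ holds on $(-\infty,T)$. The first lemma shows that
$H$ carries the radiation, and the second that $U$ is asymptotically stationary.

\begin{lem}\label{H}
We have $H\in C((0,T);\dot H^1)$, and $e^{-it\Delta}H(t)$ converges in $\dot H^1$ as
$t\to T$.
\end{lem}

\begin{proof}
On $(-\infty,T)$ we have $iH_t+\Delta H=i\delta_0u_0+G$, and $H=0$ for $t<0$. Thus
\begin{equation}\label{duh}
e^{-it\Delta}H(t)=u_0-i\int_0^te^{-it'\Delta}G(t')\,dt'.
\end{equation}
Let $\mathcal Y$ be the space of functions $\Gamma$ with
$|x|^{3/4}\Gamma\in\dot H^{3/8}(\R;L^2)$, so that
$\|\Gamma\|_{\mathcal Y}^2\sim\iint Y^{3/4}|\hat\Gamma|^2$. The dual of \eqref{ky} with
$\gamma=1/4$ gives
\begin{equation}\label{dual}
\bigg\|\int_\R e^{-it\Delta}\Gamma(t)\,dt\bigg\|_{\dot H^1}\lesssim\|\Gamma\|_{\mathcal Y}.
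\end{equation}
For each admissible $t_2$, Proposition \ref{main} shows that
$$
\|(1-\Pi)\tF\|_{\mathcal Y}^2\lesssim\sum_{j\ge0}2^{3j/4}c_{2^{-j}}^2\lesssim M^2.
$$
The other two terms of $G$ obey the same bound, by \eqref{sym} and by Hardy's
inequality. Since $3/8<1/2$, multiplication by the indicator function of a time
interval is bounded on $\mathcal Y$, uniformly in the interval. Letting $t_2\to T$, we
get $\mathbf 1_{\{t<T\}}G\in\mathcal Y$. By the density of functions which are smooth
and compactly supported in time, $\|\mathbf 1_{[t,t']}G\|_{\mathcal Y}\to0$ when $t$ and
$t'$ tend to a common limit in $[0,T]$. The lemma now follows from \eqref{duh} and
\eqref{dual}.
\end{proof}

In particular, $U=u-H$ is continuous on $(0,T)$ and bounded with values in $\dot H^1$.

\begin{lem}\label{PS}
The functions $U_t$ and $E$ belong to $L^2((0,T)\times\R^n)$. As $t\to T$, $|x|E(t)$
converges in $L^2(\R^n)$, and the limit is zero if $T=\infty$.
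\end{lem}

\begin{proof}
The first assertion follows from \eqref{Ut}, \eqref{f} and $E=f-iU_t$. Next,
$$E=-iU_t+\Pi(d-\tF)+[\Delta,\Pi]\tu+F(U).$$
The operator $|x|^2\partial_t$ acts on Fourier transforms as multiplication by a factor
of modulus $Y$. By \eqref{sym}, Proposition \ref{main} and Hardy's inequality, it maps
the first three terms to functions of norm $O(M)$ in $L^2_{t,x}$. For the last term,
Lemma \ref{nl} with $z=U_t$ gives
$\||x|^2\partial_tF(U)\|\lesssim\|U_t\|+\||x|\nabla U_t\|$. Hence
$|x|^2E_t\in L^2((-\infty,T)\times\R^n)$.

For almost every $x$ we therefore have $E(\cdot,x)\in H^1(-\infty,T)$. This function
has a limit at $T$, which is zero if $T=\infty$. Moreover
$$
\sup_t|x|^2|E(t,x)|^2\le2\|E(\cdot,x)\|_{L^2_t}\big\||x|^2E_t(\cdot,x)\big\|_{L^2_t},
$$
and the right-hand side is integrable in $x$. We conclude by dominated convergence.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm1}}
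If $T=\infty$, put $U^*=0$. If $T<\infty$, then $U(t)=\int_0^tU_t$ converges in $L^2$,
and hence weakly in $\dot H^1$, as $t\to T$; we call the limit $U^*$. Let $V(t)$ and
$V^*$ be the cylindrical forms of $U(t)$ and $U^*$. Since $\||x|E\|=\|\E(V)\|$, Lemma
\ref{PS} shows that in both cases $\E(V(t))\to\E(V^*)$ in $L^2(\Cy)$.

We recall the Brezis--Lieb splitting: if $z_k\rightharpoonup z$ in $H^1(\Cy)$, then
\begin{equation}\label{bl}
\E(z_k)-\E(z)-\E(z_k-z)\to0\quad\text{in }H^{-1}(\Cy).
\end{equation}
Take any sequence $t_k\to T$, and let $z_k=V(t_k)-V^*$. Then $z_k$ is bounded in $H^1$
and $\E(z_k)\to0$ in $H^{-1}$. If $z_k\to0$ in $L^{\beta+2}$, then pairing $\E(z_k)$
with $z_k$ shows that $z_k\to0$ in $H^1$. Otherwise, since
$$
\|z_k\|_{L^{\beta+2}}^{\beta+2}\lesssim\|z_k\|_{H^1}^2\,
\sup_j\|z_k\|_{L^{\beta+2}(\Cy_j)}^\beta,
$$
a subsequence of translates $z_k(\cdot+s_k)$ converges weakly to some $z\ne0$, and
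$\E(z)=0$. This $z$ is also the weak limit of $V(t_k)(\cdot+s_k)$, because
$|s_k|\to\infty$ when $T<\infty$. So it inherits the bound $K^{1/\beta}$ on the $X$
norm, and by Proposition \ref{static} it is the cylindrical form of a ground state.

We subtract $z(\cdot-s_k)$ from $z_k$. By \eqref{bl} we still have $\E(z_k)\to0$, and
the squared $\dot H^1$ norm drops by $\|\nabla W\|^2+o(1)$. We then repeat the
argument. Each new sequence of translations diverges from the previous ones, so each
new limit is again a weak limit of translates of $V(t_k)$. The process stops after
finitely many steps, and along a subsequence
$$
U(t_k)-U^*=\sum_{j=1}^Je^{i\theta_{j,k}}W_{\lambda_{j,k}}+o(1)\quad\text{in }\dot H^1,
\qquad\frac{\lambda_{j+1,k}}{\lambda_{j,k}}\to0.
$$
In particular the continuous function $\|\nabla(U(t)-U^*)\|^2$ accumulates, as
$t\to T$, only at integer multiples of $\|\nabla W\|^2$. It therefore converges, and
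$J$ does not depend on the sequence. Consequently
$$
\inf_{\theta_j,\lambda_j}\bigg(\Big\|U(t)-U^*-\sum_{j=1}^Je^{i\theta_j}W_{\lambda_j}
\Big\|_{\dot H^1}+\sum_{j=1}^{J-1}\frac{\lambda_{j+1}}{\lambda_j}\bigg)\to0
\quad\text{as }t\to T.
$$
Choosing near-minimizers and using Lemma \ref{H}, we obtain \eqref{res}. Here $\phi$ is
the limit of $e^{-it\Delta}H(t)$, to which we add $e^{-iT\Delta}U^*$ if $T<\infty$.

Suppose that $J\ge1$. Restricting to $\Omega_{\lambda_1(t)}$ we see that
$\lambda_1(t)\lesssim\|U(t)-U^*\|_{L^2}$ for $t$ near $T$. Since $U_t\in L^2_{t,x}$, the
right-hand side is $o(\sqrt t)$ if $T=\infty$ and $o(\sqrt{T-t})$ if $T<\infty$. This
gives the stated bounds on $\lambda_1$.

Finally, let $n=3$ and suppose that $J\ge2$. For almost every $t$ near $T$ we apply the
proof of Proposition \ref{static} to $U(t)$, keeping its notation, so that
$\|g_0\|\lesssim\|E(t)\|$. As $\nu=1/2$, \eqref{poh} gives $|v_0||v_0'|\le\frac58R^2$,
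and hence
\begin{equation}\label{R}
-\tfrac58R\le R'\le\tfrac58R+\tfrac32e^s|g_0|.
\end{equation}
The lower bound and $Q'\le3e^s|g_0|R$ imply $Q\lesssim e^s\|g_0\|R$. Let
$s_j=\log\lambda_j(t)$. The function $v_0$ is uniformly close on $[s_2,s_1]$ to the sum
of the ground states. So $|v_0(s_1)|\gtrsim1$, while the minimum of $|v_0|$ on
$[s_2,s_1]$ is $o(1)$ and is attained at an interior point $s_*$. At that point
$\re(\bar v_0v_0')=0$, so \eqref{poh} gives $|v_0||v_0'|\le Q$ and
$|v_0|^2/8\le|v_0'|^2+Q$. It follows that $R^2\lesssim Q$ at $s_*$, and hence
$R(s_*)\lesssim e^{s_*}\|g_0\|$. By the upper bound in \eqref{R},
$$1\lesssim R(s_1)\lesssim e^{s_1}\|g_0\|\lesssim\lambda_1(t)\|E(t)\|.$$
Thus $\|E(t)\|^2\gtrsim1/t$ if $T=\infty$, and $\|E(t)\|^2\gtrsim1/(T-t)$ if $T<\infty$.
This contradicts Lemma \ref{PS}, and the proof is complete. \qed

\subsubsection*{Proof of Theorem \ref{thm2}}
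The quantity $\|\nabla W\|^2$ is the integral over $\Cy$ of the power $\beta+2$ of
\eqref{sech}. Hence $\|\nabla W\|^\beta\to\nu^2$ as $\beta\to0$. Take $K=5\nu^2/2$,
which is less than $n^2/4-1$ for $n=3,4$. By Hardy's inequality, the assumption in (a)
and the condition in (b) both imply
$$
\limsup_{t\to T}\|u(t)\|_X^\beta\le2\nu^{-\beta}\|\nabla W\|^\beta<K
$$
for small $\beta$. So Theorem \ref{thm1} applies.

Conversely, suppose that \eqref{res} holds with $T=\infty$. We have
$\|e^{it\Delta}\phi\|_X\lesssim\|e^{it\Delta}\phi\|_{L^{2^*}}\to0$. Also
$\rho^{-1}\|W\|_{L^2(|x|<\rho)}$ tends to zero as $\rho\to0$ and as $\rho\to\infty$.
Since the scales decouple, $\|u(t)\|_X$ tends to $0$ if $J=0$ and to $\|W\|_X$ if
$J\ge1$. \qed

\section{Appendix}

Here we prove Lemma \ref{qual} and justify the remark on local existence. Let
$$
\mathcal S(I)=L^\infty(I;L^2)\cap L^2(I;L^{2^*,2}),\qquad
\mathcal S'(I)=L^1(I;L^2)+L^2(I;L^{\frac{2n}{n+2},2}),
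$$
where $L^{q,2}$ denotes the Lorentz space; recall that $\dot H^1\subset L^{2^*,2}$. The
endpoint Strichartz estimate of Keel and Tao \cite{KT}, in its Lorentz form, states
that a solution of $iz_t+\Delta z=\Gamma$ on $I$ satisfies
\begin{equation}\label{str}
\|z\|_{\mathcal S(I)}\le C\|z(\inf I)\|_{L^2}+C\|\Gamma\|_{\mathcal S'(I)}.
\end{equation}
Suppose that for $t\in I$ the function $u(t)$ stays within distance $\varepsilon$ in
$L^{2^*,2}$ of a fixed finite subset of $C_c^\infty(\R^n\setminus\{0\})$. Then
$|x|^{-\alpha}|u|^\beta$ is dominated by the sum of a bounded function and a function
of norm $O(\varepsilon^\beta)$ in $L^{n/2,\infty}$. By H\"older's inequality,
\begin{equation}\label{small}
\big\||x|^{-\alpha}|u|^\beta z\big\|_{\mathcal S'(I)}
\le(C\varepsilon^\beta+C_\varepsilon|I|)\|z\|_{\mathcal S(I)}.
\end{equation}
This applies, for every $\varepsilon>0$, to any $u\in C(I;\dot H^1)$ on a compact
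interval.

\subsubsection*{Proof of Lemma \ref{qual}}
On compact intervals $I$ we have $u\in L^2(I;\dot H^1)$ and
$u_t\in L^2(I;\dot H^{-1})$. By interpolation,
$$\iint_{I\times I}\frac{\|u(t)-u(t')\|_{L^2}^2}{|t-t'|^2}\,dt\,dt'<\infty.$$
Hence, for almost every $t_0$, the function $h^{-2}\|D_hu(t_0)\|_{L^2}^2$ is integrable
near $h=0$. Given a compact interval $I\subset(0,T)$, choose such a $t_0<\inf I$. Apply
\eqref{str} and \eqref{small} to the equation for $D_hu$ on finitely many short
intervals. This gives $\|D_hu\|_{\mathcal S(I)}\lesssim\|D_hu(t_0)\|_{L^2}$ for all
small $h$.

Let $\xi=(v,N(v))$, where $v$ is the cylindrical form of $u$. By H\"older's inequality
in Lorentz spaces,
$$
\|D_h\xi\|_{L^2(\Cy)}\lesssim\big\||x|^{-1}D_hu\big\|_{L^2}
+\big\||x|D_hF(u)\big\|_{L^2}\lesssim\|D_hu\|_{L^{2^*,2}}.
$$
Thus $\xi\in H^{1/2}(I;L^2(\Cy))$. In particular, for almost every $t_j\in I$,
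$$\int_I\|\xi(t)-\xi(t_j)\|^2\,\frac{dt}{|t-t_j|}<\infty.$$
Take two such times $t_1<t_2$, and subtract from $\xi$ the affine function of $t$ which
agrees with it at $t_1$ and $t_2$. The remainder, extended by zero outside
$[t_1,t_2]$, lies in $H^{1/2}(\R;L^2(\Cy))$, and it gives the term $k$. The affine part,
extended by zero, has Fourier transform
$O((1+|\omega|)^{-1}(|\xi(t_1)|+|\xi(t_2)|))$, and it gives the term $k_0$. \qed

\subsubsection*{Local existence}
We follow Kato \cite{K}. Let $u_0\in\dot H^1$ be such that
$u_1=i(\Delta u_0+F(u_0))\in L^2$. This holds for all $u_0$ in the dense class
$C_c^\infty(\R^n\setminus\{0\})$. On $I=[0,T]$ consider the functions $u$ with
$u(0)=u_0$ and $\|u_t\|_{\mathcal S(I)}\le2C\|u_1\|_{L^2}$. They form a complete metric
space for the distance $\|u-u'\|_{\mathcal S(I)}$. Each of them satisfies
$\|u(t)-u_0\|_{L^{2^*,2}}\lesssim T^{1/2}$, so the constant in \eqref{small} is as small
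as we wish when $T$ is small. The Duhamel map $\Phi$ satisfies
$$
\partial_t\Phi(u)=e^{it\Delta}u_1+i\int_0^te^{i(t-t')\Delta}\partial_{t'}F(u)\,dt'.
$$
By \eqref{str} and \eqref{small} it maps this space into itself and is a contraction.
For the fixed point we have $u_t\in C(I;L^2)$ and $F(u)\in C(I;\dot H^{-1})$, so the
equation gives $u\in C(I;\dot H^1)$. The same two estimates show that solutions are
unique in $C(I;\dot H^1)$.

\end{document}
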